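\documentclass{amsart}
\usepackage{times,amsfonts,amssymb,amsthm}

\newcommand{\IR}{{\mathbb R}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\IE}{{\mathbb E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{\overline{conv}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{corollaryint}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\title{Uniform Volume Doubling on Lie Groups from Random Walks}
\author{Claude}
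\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected Lie group of dimension $n$ with a left-invariant length metric of volume entropy $h$. We show that a ball of radius $2r$ is covered by $\exp(Cn^{11}(1+hr))$ balls of radius $r$, where $C$ is an absolute constant. For compact $G$ this proves the uniform doubling conjecture of Eldredge, Gordina and Saloff-Coste. As applications, we obtain Gaussian heat kernel bounds on Lie groups of polynomial growth with constants depending only on the dimension, and a bound on $\lambda_1\diam^2$, polynomial in the dimension, for all compact homogeneous manifolds. The proof uses the covariance of a cocycle along a random walk to construct an almost invariant ellipsoid in the Lie algebra.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Convention}
In this paper $G$ is a connected real Lie group of dimension $n\ge1$, with identity $1$ and Lie algebra $\fg$. A \emph{metric} on $G$ is a left-invariant length metric $d$ which induces the manifold topology. Left-invariant Riemannian, Finsler and Carnot--Carath\'eodory metrics are examples. Put $|g|:=d(1,g)$ and $B(r):=\{g:|g|\le r\}$. By the Hopf--Rinow theorem for length spaces (see \cite[Section 2.5]{bbi}),
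\begin{itemize}
\item $B(r)$ is a compact, symmetric, path-connected neighborhood of $1$,
\item $B(r)B(s)=B(r+s)$ for all $r,s>0$.
\end{itemize}
We write $V(r)$ for the left Haar measure of $B(r)$, and
\[
h:=\limsup_{r\to\infty}\frac1r\log V(r)
\]
for the \emph{volume entropy}. The spectral radius of a linear operator $X$ is denoted by $\rho(X)$. The letter $C$ stands for absolute constants, which may differ from line to line.

\subsection*{Formulation of the results}
Let $K(r)$ be the least number of balls of radius $r$ needed to cover $B(2r)$. Clearly $V(2r)\le K(r)V(r)$. The \emph{doubling constant} of $(G,d)$ is $\sup_r V(2r)/V(r)$.

For a fixed Riemannian or Carnot--Carath\'eodory metric, the doubling constant is finite exactly when $G$ has polynomial growth. This follows from the work of Guivarc'h \cite{guivarch} and Jenkins \cite{jenkins} on large balls and of Nagel, Stein and Wainger \cite{nsw} on small ones. The resulting bound depends on the metric. Eldredge, Gordina and Saloff-Coste conjectured in \cite{egs} that on every compact connected Lie group the doubling constants of \emph{all} left-invariant Riemannian metrics are uniformly bounded. The Bishop--Gromov inequality does not give this: already on $\mathrm{SU}(2)$, the left-invariant metrics of diameter one have no common lower bound on the Ricci curvature.

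The conjecture is clear for tori. It is proved for $\mathrm{SU}(2)$ in \cite{egs}, by estimating the volume of balls explicitly, and for quotients of $\mathrm{SU}(2)\times\IR^k$, such as $\mathrm U(2)$, in \cite{egs2}. We do not know of an earlier proof for any other compact group. Our main result applies to every connected Lie group and every metric on it.

\begin{maintheorem}\label{thm:main}
Let $G$ and $d$ be as in Convention. Then for every $r>0$
\[
hr\le \log K(r)\le Cn^{11}(1+hr).
\]
\end{maintheorem}

The lower bound is elementary, and shows that the term $hr$ is needed. The upper bound is a Bishop--Gromov type inequality in which the volume entropy replaces the curvature. Groups of polynomial growth have $h=0$, so the conjecture follows, with a constant that depends only on the dimension.

\begin{corollaryint}
Let $G$ be compact or, more generally, of polynomial growth. Then every metric on $G$ has doubling constant at most $\exp(Cn^{11})$. Moreover, there is a number $\beta$, depending only on $n$, such that the heat kernel of every left-invariant Riemannian metric on $G$ satisfies
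\[
\frac{1}{\beta V(\sqrt t)}\,e^{-\beta d(x,y)^2/t}\le p_t(x,y)\le\frac{\beta}{V(\sqrt t)}\,e^{-d(x,y)^2/(\beta t)}
\]
for all $t>0$ and $x,y\in G$, where $V$ is the Riemannian volume.
\end{corollaryint}

The heat kernel bounds are among the consequences of uniform doubling pointed out in \cite{egs}. We have not tried to optimize the exponent $11$. It cannot be lowered below $2$ (see Remark~\ref{rem:sharp}).

The proof uses little about balls other than that they are connected, and it gives the following statement about product sets.

\begin{maintheorem}\label{thm:sets}
Let $G$ be of polynomial growth and let $Q$ be a compact, symmetric, path-connected neighborhood of $1$. Then for every integer $k\ge\exp(Cn^4)$, the set $Q^{2k}$ is covered by at most $\exp(Cn^{11})$ left translates of $Q^k$.
\end{maintheorem}

Let $\lambda_1(M)$ be the first positive eigenvalue of the Laplacian on a compact connected Riemannian manifold $M$. Li \cite{li} proved that $\lambda_1(M)\diam(M)^2\ge\pi^2/4$ if $M$ is homogeneous. The problem of bounding this product from above, uniformly over the invariant metrics on a given space, also goes back to \cite{egs}. Lauret obtained such bounds for certain families of left-invariant metrics \cite{lauret1} and for spaces whose isotropy representation is multiplicity-free \cite{lauret2}. See also Judge and Lyons \cite{jl} for the relation between spectrum and volume growth on homogeneous spaces. We obtain a bound for all homogeneous spaces, which is polynomial in the dimension.

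\begin{maintheorem}\label{thm:homog}
Let $M$ be a connected homogeneous Riemannian manifold of dimension $n$ and volume entropy $h$. Then every ball of radius $2r$ in $M$ is covered by at most $\exp(Cn^{22}(1+hr))$ balls of radius $r$. If $M$ is compact, then
\[
\lambda_1(M)\diam(M)^2\le Cn^{44}.
\]
\end{maintheorem}

Our starting point is a construction of Ozawa \cite{ozawa} and of Erschler and Ozawa \cite{eo}. For a harmonic cocycle $b$ of an orthogonal representation $\pi$ and a random walk $X_k$, they write the covariance of $b(X_k)$ as $(1+T+\cdots+T^{k-1})w$, where $w$ is the covariance of one step and $T$ is the average of $\pi\otimes\pi$. After normalization, these sums converge to an invariant quadratic form. We apply the same averaging to the adjoint representation, and use the Cayley--Hamilton theorem in place of the mean ergodic theorem. After only $n^2$ steps the covariance is invariant up to a bounded factor, however degenerate $w$ may be (Section~\ref{sec:cov}). This is the source of the uniformity in the metric.

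In Section~\ref{sec:ell} we use it to find an ellipsoid in $\fg$ which contains the logarithms of certain commutators and whose exponential lies in a bounded power of a given ball. In Section~\ref{sec:paths} we deduce that a product of $2n$ paths is covered by few balls. Lebesgue's covering theorem shows that among any $n+1$ paths, one ends in such a product formed from the others, and a counting argument then bounds the size of a separated set. The Corollary and Theorem~\ref{thm:homog} are proved in Section~\ref{sec:appl}.

\section{Covariance and almost invariant ellipsoids}\label{sec:cov}

Let $W$ be a real vector space of dimension $n$, and put
\[
N:=n^2\quad\mbox{and}\quad\kappa:=6^N.
\]
We say that a set $S\subset\GL(W)$ is \emph{tame} if it is bounded in $\operatorname{End}(W)$, contains the identity operator $I$, and satisfies $\rho(s)\le2^j$ for all $j\ge1$ and $s\in S^j$. No norm on $W$ is singled out by this definition.

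We will use the following elementary fact several times. If a bounded set $\mathcal Z$ spans a vector space of dimension $l$, then there are $z_1,\ldots,z_l\in\mathcal Z$ such that every element of $\mathcal Z$ has the form $\sum_i a_iz_i$ with $|a_i|\le2$. Indeed, choose the $z_i$ so that $|\det(z_1,\ldots,z_l)|$ is at least half of its supremum, and apply Cramer's rule. We call $z_1,\ldots,z_l$ a \emph{good basis} of $\mathcal Z$.

\begin{lemma}\label{lem:cov}
Let $S\subset\GL(W)$ be tame and let $\cY\subset W$ be a bounded spanning set. Then there is a Euclidean norm on $W$, with closed unit ball $E$, such that
\[
\cY\subset E\subset 2n^2\conv(\pm S^N\cY)
\qquad\mbox{and}\qquad
\|s\|\le\kappa\ \mbox{ for all } s\in S.
\]
\end{lemma}

\begin{proof}
Take good bases $s_1,\ldots,s_l$ of $S$ and $y_1,\ldots,y_n$ of $\cY$. Note that $l\le N$. Let $X_j$ be the random walk on $\GL(W)$ which starts at $I$ and has increments uniformly distributed in $\{s_1,\ldots,s_l\}$. Put
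\[
w:=\frac1n\sum_{i=1}^n y_i\otimes y_i,\qquad
T:=\frac1l\sum_{i=1}^l s_i\otimes s_i,\qquad
\Sigma:=\sum_{j=0}^{N-1}T^jw.
\]
Thus $\Sigma$ is the covariance of $\sum_{j<N}X_j\eta_j$, where the $\eta_j$ are uniform in $\{\pm y_1,\ldots,\pm y_n\}$ and independent of each other and of the walk. This sum is the value of the translation cocycle along a random walk on the affine group of $W$.

We regard symmetric tensors as quadratic forms on $W^*$. Since $T^j=\IE[X_j\otimes X_j]$, one has
\begin{equation}\label{eq:Tjw}
(T^jw)(\xi)=\IE\bigl[\xi(X_j\eta_j)^2\bigr]\ge0\qquad(\xi\in W^*).
\end{equation}
In particular $\Sigma\ge w$ is positive definite. Moreover,
\[
|\Tr T^j|=\IE\bigl[(\Tr X_j)^2\bigr]\le n^24^j,
\]
and so $\rho(T)=\limsup_j|\Tr T^j|^{1/j}\le4$. The operator $T$ acts on the $N$-dimensional space $W\otimes W$. By the Cayley--Hamilton theorem,
\[
T^N=\sum_{j=0}^{N-1}c_jT^j\quad\mbox{with}\quad 1+\sum_j|c_j|\le5^N.
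\]
As all the forms $T^jw$ are non-negative, it follows that
\[
T\Sigma=\Sigma-w+T^Nw\le5^N\Sigma.
\]

Equip $W$ with the norm whose dual norm is $\|\xi\|_*:=2n\,\Sigma(\xi)^{1/2}$. For each $i$ we have
\[
\Sigma(s_i^*\xi)\le l\,(T\Sigma)(\xi)\le l\,5^N\Sigma(\xi),
\]
so that $\|s_i\|\le n3^N$. Hence $\|s\|\le2n^33^N\le\kappa$ for all $s\in S$. For $y\in\cY$,
\[
|\xi(y)|\le2\sum_i|\xi(y_i)|\le2n\,w(\xi)^{1/2}\le\|\xi\|_*,
\]
which means that $y\in E$. Finally, \eqref{eq:Tjw} and $I\in S$ give
\[
\|\xi\|_*\le2n^2\sup\{|\xi(y)|:y\in S^N\cY\}.
\]
This inequality between support functions is the remaining inclusion.
\end{proof}

\begin{corollary}\label{cor:norms}
Let $S\subset\GL(W)$ be tame. Then, for every norm on $W$,
\[
\sup_{s\in S^{2N}}\|s\|\le\kappa^{3N}\sup_{s\in S^N}\|s\|.
\]
\end{corollary}

\begin{proof}
Let $\cY$ be the unit ball of the given norm, and let $a$ be the supremum on the right. With $E$ as in Lemma~\ref{lem:cov}, one has $S^{2N}\cY\subset\kappa^{2N}E\subset2n^2\kappa^{2N}a\,\cY$.
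\end{proof}

\begin{remark}
Corollary~\ref{cor:norms} is close to Bochi's inequalities for the joint spectral radius \cite{bochi}. In Lemma~\ref{lem:cov} it is important for us that $E$ is controlled by the images of $\cY$ under words of bounded length, because these will be realized inside $G$.
\end{remark}

\section{An ellipsoid inside a power of a connected set}\label{sec:ell}

We begin with three lemmas on logarithms. They hold for any Euclidean norm on $\fg$. The power series of the logarithm shows that for an operator $X$,
\begin{equation}\label{eq:log}
\|X\|<\tfrac12\ \mbox{ and }\ \|e^X-I\|\le\eta\le\tfrac15\quad\Longrightarrow\quad\|X\|\le\tfrac32\eta.
\end{equation}
The first lemma is a form of the Baker--Campbell--Hausdorff formula. Only the operators $\ad Y_i$ are assumed to be small, and the vectors $Y_i$ may be long.

\begin{lemma}\label{lem:bch}
Let $Y_1,\ldots,Y_k\in\fg$ satisfy $\sigma:=\sum_i\|\ad Y_i\|\le1/10$. Then there is $Z=Z(Y_1,\ldots,Y_k)\in\fg$ such that $\exp Y_1\cdots\exp Y_k=\exp Z$ and
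\[
\|\ad Z\|\le2\sigma,\qquad \Bigl\|Z-\sum_iY_i\Bigr\|\le2\sigma\sum_i\|Y_i\|.
\]
It depends continuously on $(Y_1,\ldots,Y_k)$, and $Z(Y,0)=Y$.
\end{lemma}

\begin{proof}
Put $\psi(z):=z/(1-e^{-z})$. Its power series gives $\|\psi(X)-I\|\le\|X\|$ for $\|X\|\le1$. In the open set $\{Z:\|\ad Z\|<1/2\}$, consider the differential equation
\[
Z(0)=0,\qquad Z'(t)=\psi(\ad Z(t))Y_i\quad\mbox{for } i-1<t<i.
\]
By the formula for the differential of $\exp$, as long as the solution exists,
\[
\exp Z(t)=\exp Y_1\cdots\exp Y_{i-1}\exp((t-i+1)Y_i).
\]
Hence $\|e^{\ad Z(t)}-I\|\le e^\sigma-1$, and $\|\ad Z(t)\|\le2\sigma$ by \eqref{eq:log}. It follows that $\|Z'(t)-Y_i\|\le2\sigma\|Y_i\|$. So the solution stays in a compact subset of the domain and exists on $[0,k]$. The vector $Z:=Z(k)$ satisfies the two inequalities, and it depends continuously on the parameters of the equation. The last assertion holds because $Z(t)=tY_1$ on $[0,1]$.
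\end{proof}

\begin{lemma}\label{lem:lift}
Let $(g_t)_{0\le t\le1}$ be a continuous path in $G$ such that $g_0=1$ and $\|\Ad g_t-I\|\le\eta\le1/40$ for all $t$. Then $g_t=\exp Y_t$ for a continuous path $Y_t$ in $\fg$ with $Y_0=0$ and $\|\ad Y_t\|\le2\eta$.
\end{lemma}

\begin{proof}
By uniform continuity, we can subdivide $[0,1]$ so that on each interval $[t_j,t_{j+1}]$ one has $g_{t_j}^{-1}g_t=\exp Z_t$, with $Z_t$ continuous, $Z_{t_j}=0$ and $\|\ad Z_t\|\le1/20$. If $Y_t$ has been defined up to $t_j$, extend it by $Y_t:=Z(Y_{t_j},Z_t)$. Lemma~\ref{lem:bch} gives $\|\ad Y_t\|\le1/5$, and then \eqref{eq:log} gives $\|\ad Y_t\|\le2\eta$.
\end{proof}

\begin{lemma}\label{lem:resolvent}
Let $X$ be an operator on $\fg$ with $\rho(X)\le1/4$ and $\|e^X\|\le a$, where $a\ge2$. Then $\|X\|\le(10a)^n$.
\end{lemma}

\begin{proof}
The eigenvalues of $e^X$ are within $0.3$ of $1$, and
\[
X=\frac1{2\pi i}\int_{|z-1|=1/2}(\log z)(z-e^X)^{-1}\,dz.
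\]
On this circle $|\log z|\le1$, and by considering singular values one gets
\[
\|(z-e^X)^{-1}\|\le\frac{\|z-e^X\|^{n-1}}{|\det(z-e^X)|}\le5^n(2a)^{n-1}.\qedhere
\]
\end{proof}

We now fix some integers which depend only on $n$. Put
\[
\Lambda:=5000\,n^8\kappa^{3N}(10\kappa)^n,\qquad c:=24n^3(12\Lambda N+6).
\]
Let $m=2^p$ be the least power of two with $m\ge2(c+4n)$, and put $A:=\kappa^{4N(3p+4)}$. Then $m\ge6\Lambda$, and
\begin{equation}\label{eq:sizes}
\log m\le Cn^4,\qquad\log A\le Cn^8.
\end{equation}
We call $Q\subset G$ \emph{admissible} if it is a compact, symmetric, path-connected neighborhood of $1$ and $\Ad(Q^m)$ is tame. In this case $\Ad(Q^k)$ is tame for all $k\le m$.

For an admissible set $Q$, let $\cY$ be the path component of $0$ in the set
\[
\Bigl\{Y\in\fg:\ \exp Y\in Q^6,\ \ \rho(\ad Y)\le\frac1{4\Lambda}\Bigr\}.
\]
This definition does not involve a norm. The next proposition provides a norm adapted to $\cY$. The use of Brouwer's theorem in its proof comes from the proof of Yamabe's theorem that path-connected subgroups of Lie groups are Lie subgroups \cite{yamabe,goto}.

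\begin{proposition}\label{prop:ellipsoid}
Let $G$ be simply connected and let $Q\subset G$ be admissible. Then there is a Euclidean norm on $\fg$, with closed unit ball $E$, such that
\begin{enumerate}
\item $\cY\subset E$,
\item $\|\Ad g\|\le A$ for all $g\in Q^{8nm}$,
\item $\exp E\subset Q^c$.
\end{enumerate}
\end{proposition}

\begin{proof}
The set $\cY$ is a neighborhood of $0$, so it spans $\fg$. Let us check that it is bounded. By Lemma~\ref{lem:resolvent}, applied with any norm, the set $\ad\cY$ is bounded. Write $Y\in\cY$ as $Y'+Y''$, where $Y''$ is in the center $\mathfrak z$ of $\fg$ and $Y'$ is in a fixed linear complement of $\mathfrak z$. Then $Y'$ stays in a bounded set, and so $\exp Y''=\exp(-Y')\exp Y$ stays in a compact set. Connected normal Lie subgroups of a simply connected Lie group are closed and simply connected \cite[Section 3.18]{varadarajan}. Thus $\exp\colon\mathfrak z\to G$ is a closed embedding, and $Y''$ also stays in a bounded set.

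We take the norm given by Lemma~\ref{lem:cov} for $\cY$ and $S:=\Ad(Q^{6\Lambda})$. Then (1) holds.

To prove (2), put $a(j):=\sup\{\|\Ad g\|:g\in Q^j\}$. We have $a(N)\le\kappa^N$. Corollary~\ref{cor:norms}, applied to $\Ad(Q^k)$, gives $a(2Nk)\le\kappa^{3N}a(Nk)$ for $k=1,2,4,\ldots,m$. Hence $a(2Nm)\le\kappa^{N(3p+4)}$, and $a(8nm)\le a(2Nm)^4\le A$.

It remains to prove (3). For $Y\in\cY$, one has $e^{\Lambda\ad Y}\in S$ and $\rho(\Lambda\ad Y)\le1/4$. So $\|\ad Y\|\le(10\kappa)^n/\Lambda$ by Lemma~\ref{lem:resolvent}. Put $\cY':=S^N\cY$. Since $S$ is symmetric and $\ad(sY)=s(\ad Y)s^{-1}$ for $s\in\Ad G$, every $Y\in\pm\cY'$ satisfies
\begin{equation}\label{eq:Yprime}
\|Y\|\le\kappa^N,\qquad\|\ad Y\|\le\theta:=\frac1{5000\,n^8\kappa^N},\qquad\exp Y\in Q^{12\Lambda N+6}.
\end{equation}
Let $v_1,\ldots,v_n$ be a good basis of $\cY'$. We use it to identify $\fg$ with $\IR^n$, and write $|\cdot|_\infty$ for the maximum norm. Then $|Y|_\infty\le2$ on $\cY'$, and Lemma~\ref{lem:cov} gives
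\begin{equation}\label{eq:sup}
|Y|_\infty\le4n^2\|Y\|\qquad\mbox{for all }Y\in\fg.
\end{equation}
Each $v_i$ is joined to $0$ by a path in $\cY'$. So there are continuous maps $y_i\colon\IR\to\cY'$ with $y_i=0$ on $(-\infty,0]$ and $y_i=v_i$ on $[1,\infty)$.

Put $R:=8n^2$. Given $t=(t_1,\ldots,t_n)\in[-R,R]^n$, form a list of vectors by writing down, for $i=1,\ldots,n$ in turn, first $R$ copies of $-v_i$ and then the vectors
\[
y_i(t_i+R-l),\qquad l=0,\ldots,2R-1.
\]
The list has $k:=3Rn=24n^3$ terms. They lie in $\pm\cY'$ and depend continuously on $t$. Their sum is
\[
\sum_{i=1}^n\bigl(\lfloor t_i\rfloor v_i+y_i(t_i-\lfloor t_i\rfloor)\bigr),
\]
which differs from $t$ by at most $2n+1$ in the norm $|\cdot|_\infty$.

As $k\theta\le1/10$, Lemma~\ref{lem:bch} applies to this list. Denote the resulting vector by $\Phi(t)$. The map $\Phi$ is continuous, and $\exp\Phi(t)\in Q^c$ by \eqref{eq:Yprime}. By \eqref{eq:Yprime} and \eqref{eq:sup},
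\[
|\Phi(t)-t|_\infty\le2n+1+4n^2\cdot2k^2\theta\kappa^N\le2n+2\le4n^2.
\]
If $Y\in E$, then $|Y|_\infty\le4n^2$, so $t\mapsto Y+t-\Phi(t)$ maps the cube $[-R,R]^n$ into itself. By Brouwer's theorem this map has a fixed point $t$. Then $Y=\Phi(t)$ and $\exp Y\in Q^c$.
\end{proof}

\section{Products of paths and covering numbers}\label{sec:paths}

Theorems~\ref{thm:main} and~\ref{thm:sets} will be deduced from the following statement.

\begin{theorem}\label{thm:technical}
Let $G$ be simply connected and let $Q\subset G$ be admissible. Then $Q^{2m}\subset FQ^m$ for a set $F\subset G$ with at most $\exp(Cn^{11})$ elements.
\end{theorem}

Until the end of its proof, we fix $G$ and $Q$ as in the theorem and the norm given by Proposition~\ref{prop:ellipsoid}. Put
\[
L:=8n^2m,\qquad\ve:=\frac1{400L^2A^5},
\]
and consider the symmetric set
\[
U:=\{u\in Q^2:\ \|\Ad u-I\|\le\ve\ \mbox{ and }\ \|\Ad u^{-1}-I\|\le\ve\}.
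\]
Elements of $U$ need not be close to $1$, and $U$ need not be connected. We will use that commutators with them are nevertheless under control. Passing to elements with small linear part and taking commutators is the classical device of Jordan, Bieberbach and Zassenhaus.

Recall that a $\delta$-separated subset of a ball of radius $R$ in an $l$-dimensional normed space has at most $(1+2R/\delta)^l$ points. Let $F_0$ be a maximal subset of $Q$ such that $\|\Ad f-\Ad f'\|\ge\ve/A$ for distinct $f,f'\in F_0$. Since $\|\Ad q\|\le A$ on $Q$, we have
\begin{equation}\label{eq:F0}
Q\subset F_0U\qquad\mbox{and}\qquad\#F_0\le(1+2A^2/\ve)^N.
\end{equation}

\begin{lemma}\label{lem:conjugates}
The set of all products
\[
(g_1^{-1}u_1g_1)\cdots(g_{2n}^{-1}u_{2n}g_{2n}),\qquad u_j\in U,\quad g_j\in Q^{4nm},
\]
is covered by at most $(9LA)^n$ left translates of $Q^{c+4n}$.
\end{lemma}

\begin{proof}
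Write $\langle g,u\rangle:=g^{-1}ugu^{-1}$. Let $q\in Q$ and $u\in U$, and let $q_t$ be a path in $Q$ from $1$ to $q$. The path $\langle q_t,u\rangle$ starts at $1$, lies in $Q^6$, and satisfies
\[
\|\Ad\langle q_t,u\rangle-I\|\le(1+A^2\ve)(1+\ve)-1\le3A^2\ve.
\]
By Lemma~\ref{lem:lift}, it is the exponential of a path $Y_t$ which starts at $0$ and satisfies $\|\ad Y_t\|\le6A^2\ve\le1/(4\Lambda)$. So $Y_1\in\cY\subset E$. Thus
\begin{equation}\label{eq:comm}
\langle q,u\rangle=\exp Y\quad\mbox{with}\quad\|Y\|\le1\ \mbox{ and }\ \|\ad Y\|\le6A^2\ve.
\end{equation}

The identity $\langle gq,u\rangle=q^{-1}\langle g,u\rangle q\cdot\langle q,u\rangle$ shows that each $\langle g_j,u_j\rangle$ is a product of $4nm$ conjugates of elements \eqref{eq:comm} by elements of $Q^{4nm}$. In the given product, we substitute $g_j^{-1}u_jg_j=\langle g_j,u_j\rangle u_j$ and move the factors $u_j$ to the right. The product takes the form $x\cdot u_1\cdots u_{2n}$. Here $u_1\cdots u_{2n}\in Q^{4n}$, and $x$ is a product of $L$ conjugates of elements \eqref{eq:comm} by elements of $Q^{4nm+4n}\subset Q^{8nm}$.

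By Proposition~\ref{prop:ellipsoid}(2), each of these conjugates equals $\exp Y'$ with $\|Y'\|\le A$ and $\|\ad Y'\|\le6A^4\ve$. Lemma~\ref{lem:bch} now shows that $x\in\exp\mathcal Z$, where
\[
\mathcal Z:=\{Z\in\fg:\ \|Z\|\le2LA,\ \ \|\ad Z\|\le12LA^4\ve\}.
\]
Suppose that $Z,Z'\in\mathcal Z$ and $\|Z-Z'\|\le1/2$. By Lemma~\ref{lem:bch} again, $\exp(-Z)\exp Z'$ is the exponential of a vector of norm at most
\[
\tfrac12+2\cdot24LA^4\ve\cdot4LA\le1.
\]
Hence $\exp Z'\in(\exp Z)Q^c$ by Proposition~\ref{prop:ellipsoid}(3). A maximal $\frac12$-separated subset of $\mathcal Z$ has at most $(9LA)^n$ points, and the lemma follows.
\end{proof}

For each $x\in Q^{2m}$, write $x=q_1\cdots q_{2m}$ with $q_i\in Q$ and join each $q_i$ to $1$ inside $Q$. Concatenating translates of these paths, we obtain a path $\gamma_x\colon[0,1]\to G$ from $1$ to $x$. Its image $\Gamma_x$ is contained in the union of the sets $q_1\cdots q_iQ$, $0\le i<2m$. By \eqref{eq:F0},
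\begin{equation}\label{eq:track}
\Gamma_x\subset F_xU\quad\mbox{for some }F_x\subset Q^{2m}\mbox{ with }\#F_x\le2m\,\#F_0.
\end{equation}

\begin{lemma}\label{lem:products}
For any $x_1,\ldots,x_{2n}\in Q^{2m}$ and any fixed choice of signs, the set $\Gamma_{x_1}^{\pm1}\cdots\Gamma_{x_{2n}}^{\pm1}$ is covered by at most
\[
J:=(2m\,\#F_0)^{2n}(9LA)^n\le\exp(Cn^{11})
\]
left translates of $Q^{c+4n}$.
\end{lemma}

\begin{proof}
By \eqref{eq:track}, an element of this set is a product of $2n$ factors of the form $f_ju_j$ or $u_jf_j$, with $f_j\in F_{x_j}^{\pm1}$ and $u_j\in U$. It can be rewritten as
\[
f_1\cdots f_{2n}\cdot(g_1^{-1}u_1g_1)\cdots(g_{2n}^{-1}u_{2n}g_{2n}),
\]
where $g_j\in Q^{4nm}$ is the product of those $f_i$ which stand to the right of $u_j$. There are at most $(2m\,\#F_0)^{2n}$ possibilities for $f_1\cdots f_{2n}$, and Lemma~\ref{lem:conjugates} applies to the rest. By \eqref{eq:sizes} and \eqref{eq:F0}, we have $\log\#F_0\le Cn^{10}$, which gives the bound on $J$.
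\end{proof}

The next lemma is a standard consequence of dimension theory.

\begin{lemma}\label{lem:lebesgue}
For every continuous map $\Psi\colon[0,1]^{n+1}\to G$, some fiber of $\Psi$ meets two opposite faces of the cube.
\end{lemma}

\begin{proof}
Otherwise the images of opposite faces are disjoint compact sets. So the image of $\Psi$ has a finite open cover such that the preimage of no member meets two opposite faces. A compact subset of an $n$-manifold has covering dimension at most $n$. After refining the cover, we may therefore assume that no point lies in more than $n+1$ members. The preimages then contradict Lebesgue's covering theorem (see \cite{hw}): if no member of a finite open cover of $[0,1]^{n+1}$ meets two opposite faces, then some point lies in at least $n+2$ members.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
Let $\cX$ be a maximal subset of $Q^{2m}$ such that $x^{-1}y\notin Q^m$ for distinct $x,y\in\cX$. It is finite by compactness, and $Q^{2m}\subset\cX Q^m$. Since $2(c+4n)\le m$, a left translate of $Q^{c+4n}$ contains at most one point of $\cX$.

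Take any $(x_0,\ldots,x_n)\in\cX^{n+1}$, and apply Lemma~\ref{lem:lebesgue} to
\[
\Psi(t_0,\ldots,t_n):=\gamma_{x_0}(t_0)\cdots\gamma_{x_n}(t_n).
\]
We obtain an index $i$ and points $t,t'$ with $t_i=1$, $t_i'=0$ and $\Psi(t)=\Psi(t')$. Solving this equation for $x_i=\gamma_{x_i}(1)$ gives
\[
x_i\in(\Gamma_{x_0}\cdots\Gamma_{x_{i-1}})^{-1}\,(\Gamma_{x_0}\cdots\Gamma_{x_{i-1}})\,(\Gamma_{x_{i+1}}\cdots\Gamma_{x_n})\,(\Gamma_{x_{i+1}}\cdots\Gamma_{x_n})^{-1}.
\]
The right-hand side has $2n$ factors and does not depend on $x_i$. By Lemma~\ref{lem:products}, it contains at most $J$ points of $\cX$. Thus each index $i$ occurs for at most $J(\#\cX)^n$ tuples. It follows that
\[
(\#\cX)^{n+1}\le(n+1)J(\#\cX)^n,
\]
and so $\#\cX\le(n+1)J\le\exp(Cn^{11})$.
\end{proof}

To apply Theorem~\ref{thm:technical} to balls, we need to bound eigenvalues by the volume entropy. The following lemma is a quantitative form of the easier half of the Guivarc'h--Jenkins criterion for polynomial growth \cite{guivarch,jenkins}. From now on $G$ is not assumed to be simply connected.

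\begin{lemma}\label{lem:entropy}
For every metric on $G$ and every $g\in G$, one has $\rho(\Ad g)\le e^{2h|g|}$.
\end{lemma}

\begin{proof}
We may assume that $\lambda:=\rho(\Ad g)>1$. Decompose $\fg=\bigoplus_\mu\fg_\mu$ according to the moduli $\mu$ of the eigenvalues of $\Ad g$. Then $[\fg_\lambda,\fg_\mu]\subset\fg_{\lambda\mu}$, so $\ad Y$ is nilpotent for $Y\in\fg_\lambda$. Hence $\ad Y$ is a fixed polynomial in $\Ad(\exp Y)$ for such $Y$. The map $\ad$ is injective on $\fg_\lambda$, because $\Ad g$ fixes the center of $\fg$ pointwise. Therefore, for any fixed norm, there is $b>0$ such that every $Y\in\fg_\lambda$ with $\exp Y\in B(2)$ satisfies $\|Y\|\le b$.

Choose a non-zero $Y\in\fg_\lambda$ with $\exp([0,1]Y)\subset B(1)$, and put $Y_j:=(\Ad g)^jY$. Then $\|Y_j\|^{1/j}\to\lambda$ and $\exp([0,1]Y_j)\subset B(2j|g|+1)$. The points $\exp(tY_j)$, where $t\in[0,1]$ is a multiple of $2b/\|Y_j\|$, have mutual distances greater than $2$. Hence
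\[
V(2j|g|+2)\ge\frac{\|Y_j\|}{2b}V(1).
\]
Letting $j\to\infty$, we get $\log\lambda\le2h|g|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $B(2r)\subset FB(r)$, then by induction
\begin{equation}\label{eq:iterate}
B(s+jr)\subset F^jB(s)\qquad\mbox{for all }s\ge r\mbox{ and }j\ge1.
\end{equation}
This gives $hr\le\log K(r)$. In particular $h$ is finite.

For the upper bound, suppose first that $3hr\le1$. Lift the metric to the universal cover $\tilde G$. The balls $\tilde B(s)$ of $\tilde G$ project onto the balls $B(s)$, and have the same images under $\Ad$. By Lemma~\ref{lem:entropy}, every $g\in\tilde B(jr)$ satisfies $\rho(\Ad g)\le e^{2j/3}\le2^j$. So $Q:=\tilde B(r/m)$ is admissible. Applying Theorem~\ref{thm:technical} and projecting to $G$, we obtain $\log K(r)\le Cn^{11}$.

If $3hr>1$, put $r_0:=1/(3h)$. By \eqref{eq:iterate} at the scale $r_0$, we have $K(r)\le K(r_0)^{\lceil3hr\rceil}$, and the previous case applies to $r_0$.
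\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
Let $\pi\colon\tilde G\to G$ be the universal cover. Choose a compact, symmetric, path-connected neighborhood $P$ of $1$ in $\tilde G$ with $\pi(P)\subset Q$. Cover $Q$ by finitely many sets $q_i\pi(P)$ with $q_i\in Q$. Join $1$ to each $q_i$ inside $Q$, and let $\Gamma$ be the union of the lifts of these paths starting at $1$. Then $\tilde Q:=\Gamma P\cup P\Gamma^{-1}$ is a compact, symmetric, path-connected neighborhood of $1$, and $Q\subset\pi(\tilde Q)\subset Q^2$.

Since $G$ has polynomial growth, Lemma~\ref{lem:entropy} gives $\rho(\Ad g)\le1$ for all $g$. So every power of $\tilde Q$ is admissible. Given $k\ge2m$, choose an integer $j\ge1$ with $2jm\le k\le4jm$. Theorem~\ref{thm:technical} gives $\tilde Q^{2jm}\subset F\tilde Q^{jm}$ with $\#F\le\exp(Cn^{11})$. Hence
\[
Q^{2k}\subset\pi(\tilde Q^{8jm})\subset\pi(F^7\tilde Q^{jm})\subset\pi(F)^7Q^k.\qedhere
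\]
\end{proof}

\begin{remark}\label{rem:sharp}
The model filiform group of dimension $n\ge3$, with its Carnot--Carath\'eodory metric, has $V(2r)=2^{1+n(n-1)/2}V(r)$. So the logarithm of the best doubling constant for $n$-dimensional groups of polynomial growth lies between a multiple of $n^2$ and a multiple of $n^{11}$. We do not know its true order.
\end{remark}

\begin{remark}
Connectedness of $Q$ cannot be omitted in Theorem~\ref{thm:sets}. Let $a,b\in\mathrm{SO}(3)$ generate a free group of rank two, and let $Q$ be the $\delta$-neighborhood of $\{1,a^{\pm1},b^{\pm1}\}$ in a bi-invariant metric. For any given $k$, one has $\vol(Q^{2k})\ge3^k\vol(Q^k)$ once $\delta$ is small enough.
\end{remark}

\section{Heat kernels and homogeneous manifolds}\label{sec:appl}

We recall a theorem of Grigor'yan and Saloff-Coste (see \cite[Chapter 5]{sc}). Suppose that all balls in a complete Riemannian manifold satisfy $\vol B(x,2r)\le D\vol B(x,r)$, and that for all smooth $f$
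\[
\inf_{a\in\IR}\int_{B(x,r)}|f-a|^2\le D'r^2\int_{B(x,3r)}|\nabla f|^2.
\]
Then the heat kernel satisfies two-sided Gaussian bounds as in the Corollary, with constants depending only on $D$ and $D'$.

\begin{proof}[Proof of the Corollary]
Since $h=0$, Theorem~\ref{thm:main} bounds the doubling constant by $D:=\exp(Cn^{11})$. The Poincar\'e inequality follows by the well-known argument of Varopoulos, which we repeat. By Lemma~\ref{lem:entropy}, applied to $g$ and $g^{-1}$, one has $|\det\Ad g|=1$ for all $g$, so $G$ is unimodular. Integrating along a geodesic from $1$ to $y\in B(2r)$ and using right invariance of the volume, we get
\[
\int_{B(r)}|f(xy)-f(x)|^2\,dx\le4r^2\int_{B(3r)}|\nabla f|^2.
\]
If $a$ is the mean of $f$ on $B(r)$, it follows that
\[
\int_{B(r)}|f-a|^2\le\frac1{V(r)}\int_{B(2r)}\int_{B(r)}|f(xy)-f(x)|^2\,dx\,dy\le4Dr^2\int_{B(3r)}|\nabla f|^2.
\]
So the theorem above applies with $D'=4D$.
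\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homog}]
In this proof, $G$ is the identity component of the isometry group of $M$. It is a Lie group of dimension at most $n(n+1)/2\le n^2$, it acts transitively, and the stabilizer $H$ of a point $o$ is compact. Choose a complement of the Lie algebra of $H$ in $\fg$, and give it the inner product of $T_oM$. Extend this inner product to $\fg$ so that the two summands are orthogonal. For the resulting left-invariant metric, the orbit map $G\to M$ is a Riemannian submersion with fibers isometric to $H$. It maps balls onto balls of the same radius, and $V(r)\le\vol(H)\vol B_M(o,r)$. So the volume entropy of $G$ is at most that of $M$, and the first assertion follows from Theorem~\ref{thm:main}.

Now let $M$ be compact, of diameter $\Delta$, and let $v(r)$ be the volume of a ball of radius $r$ in $M$. By the first assertion, there is an integer $k$ with $1\le k\le Cn^{22}$ and $v(\Delta/2)\le e^kv(\Delta/4)$. Divide $[\Delta/4,\Delta/2]$ into $k$ intervals of length $\delta:=\Delta/(4k)$. One of them, say $[s,s+\delta]$, satisfies $v(s+\delta)\le e\,v(s)$. For $x\in M$, the function
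\[
f_x:=\min\{1,\ \delta^{-1}(s+\delta-d(x,\cdot))_+\}
\]
then has Rayleigh quotient at most $e/\delta^2$. If $d(x,y)=\Delta$, the functions $f_x$ and $f_y$ are non-zero on disjoint open sets. By the min-max principle,
\[
\lambda_1(M)\le\frac{16e\,k^2}{\Delta^2}\le\frac{Cn^{44}}{\Delta^2}.\qedhere
\]
\end{proof}

\begin{remark}
By Theorem~\ref{thm:homog} and Gromov's compactness criterion (see \cite{bbi}), the connected homogeneous Riemannian manifolds of bounded dimension and bounded volume entropy form a precompact family in the pointed Gromov--Hausdorff topology. No curvature assumption is needed.
\end{remark}

\end{document}
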